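\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=25mm,right=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\widetilde}

\title{Arithmetic Monodromy of Fermat Deformations\\ and of Hyperplane Sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The monodromy group of a family of projective hypersurfaces can have infinite index in the group of integral points of its Zariski closure. We prove that this does not happen for a Fermat deformation whose exponents cannot be covered by \(24\) parallel hyperplanes. This number is independent of the dimension, the degree and the symmetry group. The result follows from an arithmeticity theorem for hyperplane sections of possibly singular projective varieties and of their finite Galois covers.
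\end{abstract}

\section{Introduction}

The monodromy group of a Gauss--Manin connection preserves a lattice. It is called \emph{arithmetic} if it has finite index in the group of integral points of its Zariski closure, and \emph{thin} otherwise. The question of arithmeticity goes back to Griffiths and Schmid \cite{GS}. For hyperplane sections of a smooth projective variety, the Zariski closure was determined by Deligne \cite[\S4.4]{De}. Beauville \cite{Be} proved arithmeticity for the universal families of hypersurfaces and complete intersections, using theorems of Ebeling \cite{Eb} and Janssen \cite{Ja}. Smaller families can behave differently. For example, the monodromy on the invariant part of the cohomology of
\[
X_1^5+\cdots+X_5^5+\lambda X_1X_2X_3X_4X_5=0
\]
is thin \cite{BT}. Both behaviours occur in infinitely many hypergeometric families \cite{FMS,SV}. One would therefore like to read off arithmeticity from the monomials of a family.

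We consider the Fermat deformation
\begin{equation}\label{eq:family}
F_A=\sum_{i=1}^n\lambda_iX_i^d+\sum_{j=n+1}^m\lambda_jX^{a_j}=0,\qquad d\ge n\ge3,
\end{equation}
where \(A\) is the set of the \(m\) distinct exponents, all of degree \(d\). The finite group \(G_A\) of diagonal projective transformations preserving every member acts on the primitive cohomology. Negishi \cite{Ne} described each eigenspace by GKZ systems and deduced that it is irreducible when nonzero. We determine the monodromy group up to finite index. Let \(w(A)\) be the least number of parallel hyperplanes of the affine span of \(A\) that cover \(A\). \emph{If \(w(A)\ge25\), the monodromy group has finite index in the group of all \(G_A\)-equivariant isometries of the primitive integral cohomology} (Theorem~\ref{thm:fermat}). For instance, \(23\) deformation monomials in general position suffice, whatever \(n\) is.

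More generally, let \(X\subset\PP^N\) be an irreducible variety of dimension at least two, with arbitrary singularities. Take a finite \'etale Galois cover of a smooth open subset, with any group \(G\), and pull back the hyperplane sections. Our main result is the following (Theorem~\ref{thm:main}). \emph{Unless \(X\) is covered by curves each lying in a linear space of dimension at most \(23\), the monodromy group has finite index in the group of all \(G\)-equivariant isometries of the vanishing lattice.} For trivial \(G\) we restrict the exceptions further: if the monodromy is thin, then \(X\) is covered by lines or by divisors whose span is bounded in terms of \(\dim X\) (Theorem~\ref{thm:divisors}). We do not decide the remaining cases, and we do not expect the constants to be optimal.

The classical method starts from a member with a prescribed singularity. Our linear systems are in general too small for this, and they need not even generate \(2\)-jets. Instead, a bound on contact loci gives a \emph{complete} surface of hyperplane sections, all with a sufficiently degenerate isolated singularity at one point. The local monodromy supplies unipotent elements. Bertini's theorem, applied to a translate of this surface, shows that their parameters can be multiplied by elements of \(\Q[G]\). We then propagate these elements through the whole lattice.

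Our work is closest to \cite{Be}. Arithmeticity with a finite group action is known for large classes of covers of curves \cite{Lo,GLLM,Ve}, and our propagation lemma is a variant of the way in which unitary groups are enlarged in \cite{Ve}. For cyclic covers of projective spaces, Zariski closures were studied in \cite{CT}. Complete linear systems on smooth toric surfaces are treated in \cite{Sa}, and the problem for toric Calabi--Yau hypersurfaces is raised in \cite{Lu}. We also use ideas from the connectedness theorems of Fulton--Hansen and Deligne \cite{FL}, and the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

Section~2 collects facts on vanishing cycles and Hermitian modules. Section~3 proves the main theorem. Section~4 constructs the singular sections needed there and proves Theorem~\ref{thm:divisors}. Section~5 returns to the family \eqref{eq:family}.

\section{Preliminaries}

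\subsection{Vanishing cycles}

Let \(X\subsetneq\PP^N\) be an irreducible nondegenerate complex variety of dimension \(r\ge2\), and let \(E\) be the space of linear forms. Let \(X^\circ\) be a dense Zariski open subset of the smooth locus, and let \(\pi:\wt X\to X^\circ\) be a connected finite \'etale Galois cover with group \(G\). For a hyperplane \(f\in\PP(E)\), put
\[
Z_f=\pi^{-1}(X^\circ\cap\{f=0\}).
\]
Choose a Whitney stratification of \(X\) with open stratum \(X^\circ\). Over the set \(U\) of hyperplanes transversal to all strata, the \(Z_f\) form a \(G\)-equivariant fibre bundle.

The \emph{span} of a subvariety means the dimension of its linear span. We say that \(X\) is \emph{covered} by subvarieties of a given dimension and span if one of them passes through a very general point. They form countably many families, so otherwise a very general point lies on none of them.

Let \(E_k(x)\subset E\) consist of the forms whose restriction to \(X\) vanishes to order at least \(k\) at \(x\). The variety
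\[
\Lambda=\{(x,f)\mid x\in X^\circ,\ f\in\PP(E_2(x))\}
\]
and its pullback \(\wt\Lambda\) to \(\wt X\) are irreducible of dimension \(N-1\). We write \(p\) for their projections to \(\PP(E)\). The closure of the image is the dual variety \(X^\vee\).

Suppose that \(X^\vee\) is a hypersurface; this will follow from the hypotheses of our theorems. By biduality it has a dense open subset \(D\) whose members have a single nondegenerate tangency with \(X^\circ\) and are otherwise transversal to all strata. We take \(D\) smooth and open in \(\PP(E)\setminus U\). A point \((\wt x,f)\in\wt\Lambda\) over \(D\) determines, up to sign, a class \(\delta(\wt x,f)\in H_{r-1}(Z_{f'},\Z)\) for \(f'\in U\) near \(f\). The parallel transports of these classes are the \emph{vanishing cycles}.

\begin{definition}
Let \(V\) be the \(\Q\)-span of the vanishing cycles, divided by the radical of the intersection form \(\langle\ ,\ \rangle\) on this span. Let \(V_\Z\) be the lattice that they generate in \(V\), and let \(\Gamma\) be the image of \(\pi_1(U)\) in the group \(\Aut_G(V_\Z)\) of isometries commuting with \(G\).
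\end{definition}

If \(X=X^\circ\) and \(G=1\), then \(V\) is the usual vanishing homology. We use the same letter for a local system and its fibre. Since \(\wt\Lambda\) is irreducible, the vanishing cycles form one \(\Gamma\)-orbit up to sign.

Put \(\varepsilon=(-1)^{r-1}\) and \(R=\Q[G]\), with the involution \(g^*=g^{-1}\). Then
\[
h(v,w)=\sum_{g\in G}\langle v,gw\rangle g
\]
is nondegenerate, is \(R\)-linear in \(v\), and satisfies \(h(w,v)=\varepsilon h(v,w)^*\). Orthogonality always refers to \(h\). By the Picard--Lefschetz formula, each vanishing cycle \(\delta\) gives an element \(T_\delta(v)=v\pm h(v,\delta)\delta\) of \(\Gamma\), the sign depending only on \(r\). The \(T_\delta\) generate a normal subgroup \(\Gamma_0\). It may be proper, because \(\PP(E)\setminus U\) may be reducible.

Our model singularity is
\[
\kappa=z_1^3+z_2^{13}+z_3^2+\cdots+z_r^2 ,
\]
with the weights \((\frac13,\frac1{13},\frac12,\ldots,\frac12)\). Its Milnor lattice is unimodular of rank \(24\). It is symplectic for even \(r\), and has signature \((4,20)\) or \((20,4)\) for odd \(r\). Thus its Witt index over \(\Q\) is at least four. Adding terms of weight greater than one does not change the intersection matrices of its distinguished bases. An isolated singularity is \emph{adjacent to \(\kappa\)} if arbitrarily small deformations of it have a critical point of this form.

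\begin{theorem}[Ebeling \cite{Eb}, Janssen \cite{Ja}; see \cite{Eb2}]\label{thm:EJ}
The monodromy group of \(\kappa\) has finite index in the isometry group of its Milnor lattice.
\end{theorem}

\begin{definition}
A \emph{block} is the \(\Q\)-span of vanishing cycles \(\delta_1,\ldots,\delta_{24}\) such that \((h(\delta_i,\delta_j))\) has entries in \(\Z\) and is the intersection matrix of a distinguished basis of \(\kappa\).
\end{definition}

Suppose that the section defined by \(f_0\) has an isolated singular point \(y\in X^\circ\), and fix a lift \(\wt y\). Choose a Milnor ball \(B\) at \(y\), with lift \(\wt B\ni\wt y\). Choose a small ball \(O\) around \(f_0\) in \(\PP(E)\), so that all sections in \(O\) are smooth along \(\partial B\) and transversal to it. Transport within \(O\cap U\) the classes \(\delta(\wt x,f)\) with \(\wt x\in\wt B\) and \(f\in O\cap D\). Their \(\Q\)-span \(L\) is a local subsystem of \(V|_{O\cap U}\). We call it a \emph{local lattice} at \(\wt y\), and we call these classes the vanishing cycles of \(L\). A \emph{block of \(L\)} is a block spanned by \(24\) of them.

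\begin{lemma}\label{lem:local}
In this situation \(X^\vee\) is a hypersurface, and the following hold.
\begin{enumerate}[(1)]
\item The form \(h\) takes rational values on \(L\).
\item Up to sign, the vanishing cycles \(\delta\) of \(L\) form one orbit under the group generated by the corresponding \(T_\delta\).
\item If the singularity is adjacent to \(\kappa\), then \(L\) has a block.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \(\ell\in E\) without zeros on \(B\). For a general pair \((f',\ell')\) near \((f_0,\ell)\), the function \(f'/\ell'\) has critical points in \(B\). Hence a general line meets \(X^\vee\), which is therefore a hypersurface. This line meets \(X^\vee\) only in \(D\), so \(f'/\ell'\) is a Morsification of \(f_0/\ell\). The vanishing cycles of \(L\) are thus the images of those of the singularity.

Statement (1) holds because the translates of \(\wt B\) are disjoint. Statement (2) is the transitivity theorem of Gabrielov and Lazzeri. Statement (3) holds because a distinguished basis of a nearby singularity extends to a distinguished basis of the given one. See \cite{Eb2} for these facts.
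\end{proof}

\subsection{Hermitian modules and unipotent elements}

Let \(R_0\) denote \(\Q\) or \(R\). When we consider an \(R_0\)-submodule of \(V\), we assume that \(h\) takes values in \(R_0\) on it. A \emph{hyperbolic pair} is a pair \((e,e')\) with \(h(e,e)=h(e',e')=0\) and \(h(e',e)=1\).

\begin{lemma}\label{lem:witt}
If an \(R_0\)-submodule \(M\) contains \(k\) mutually orthogonal hyperbolic pairs, then the common kernel of any \(k-1\) linear forms \(M\to R_0\) contains a hyperbolic pair.
\end{lemma}

\begin{proof}
We may assume that the pairs span \(M\). It suffices to find \(k-1\) orthogonal pairs in \(q^\perp\) for any \(q\in M\). Write the annihilator of \(q\) as \(R_0(1-\iota)\), with \(\iota\) idempotent. If \((e,e')\) is the first pair, then \(q\mapsto\iota e+\frac12h(q,q)e'\) embeds \(R_0q\) isometrically into \(R_0e+R_0e'\). Witt's extension theorem, applied to each simple factor of \(R_0\), gives the claim.
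\end{proof}

Let \(\n\) be the set of nilpotent \(\xi\in\operatorname{End}_R(V)\) such that \(\exp(k\xi)\in\Gamma\) for some integer \(k\ge1\). For \(x,y\in V\), define a skew-adjoint endomorphism by
\[
(x\wedge y)(v)=h(v,x)y-\varepsilon h(v,y)x.
\]
If \(h(e,e)=0\), then \(e\wedge e^\perp\) is the Lie algebra of a unipotent \(\Q\)-group. The elements of \(\n\) in it form the Lie algebra of the Zariski closure of its intersection with \(\Gamma\). Therefore
\[
N(e)=\{y\in e^\perp\mid e\wedge y\in\n\}
\]
is a \(\Q\)-subspace. If \(\xi\in\n\) and \(\xi e=0\), then conjugation by \(\exp(k\xi)\) shows that \(N(e)\) is stable under \(\exp(k\xi)\), hence under \(\xi\). In particular:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{if } x\wedge y\in\n,\quad x,y\in e^\perp,\quad z\in N(e),\quad h(z,x)=1,\quad h(z,y)=0,\\
\text{then } y=(x\wedge y)(z)\in N(e).
\end{gathered}
\end{equation}

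\begin{definition}
A nondegenerate \(R_0\)-submodule \(M\) is \emph{full} if it contains four mutually orthogonal hyperbolic pairs and \(M\cap e^\perp\subset N(e)\) for every \(e\in M\) with \(h(e,e)=0\).
\end{definition}

Every block \(W\) is full over \(\Q\). Indeed, its transformations \(T_{\delta_i}\) are \(R\)-linear and trivial on \(W^\perp\), so this follows from Theorem~\ref{thm:EJ}.

\begin{theorem}[Tits, Vaserstein, Raghunathan, Venkataramana; see \cite{Ve,Ve2}]\label{thm:RV}
Let \(H\) be a connected \(\Q\)-simple group of real rank at least two. Let \(H^\pm\) be the unipotent radicals of two opposite proper parabolic \(\Q\)-subgroups. Any finite-index subgroups of \(H^+(\Z)\) and \(H^-(\Z)\) together generate a finite-index subgroup of \(H(\Z)\).
\end{theorem}

\begin{proposition}\label{prop:criterion}
Let \(M\) be a nondegenerate \(R\)-submodule containing four mutually orthogonal hyperbolic pairs. Suppose that \(M\cap u^\perp\subset N(u)\) and \(M\cap u'^\perp\subset N(u')\) for one hyperbolic pair \((u,u')\) in \(M\). Then \(\Gamma\) contains an arithmetic subgroup of \(\Aut_R(M,h)\), acting trivially on \(M^\perp\). In particular, \(M\) is full.
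\end{proposition}

\begin{proof}
The group \(\Aut_R(M,h)\) is a product of classical groups, indexed by the simple factors of \(R\). The derived group of the identity component of each is \(\Q\)-simple of \(\Q\)-rank at least four. Its central torus has compact real points, because \(*\) acts on the centre of \(R\) by complex conjugation.

The stabilizers of \(Ru\) and \(Ru'\) are opposite parabolic subgroups, proper in every factor. Their unipotent radicals have Lie algebras \(u\wedge(M\cap u^\perp)\) and \(u'\wedge(M\cap u'^\perp)\). By hypothesis, \(\Gamma\) meets these radicals in Zariski dense, hence arithmetic, subgroups. Now apply Theorem~\ref{thm:RV} to each factor.
\end{proof}

\section{The Monodromy Group of a Family of Hyperplane Sections}

\subsection{Propagation of unipotent elements}

\begin{lemma}\label{lem:chain}
Let \(M\) be a full \(R_0\)-submodule and let \(\mathcal S\) be a set of vanishing cycles. Assume that \(h\) takes values in \(R_0\) on the span of \(M\) and \(\mathcal S\). Put \(L=\sum_\gamma\gamma M\), where \(\gamma\) runs through the group generated by the \(T_\delta\) with \(\delta\in\mathcal S\). Then \(L\cap e^\perp\subset N(e)\) for every hyperbolic pair \((e,e')\) in \(M\).
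\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:step}
\gamma M\cap e^\perp\subset N(e),
\end{equation}
by induction on the word length of \(\gamma\). It holds for \(\gamma=1\). Assume it for \(\gamma\), put \(M'=\gamma T_\delta^{\pm1}M\), and let \(y\in M'\cap e^\perp\). By Lemma~\ref{lem:witt}, \(M'\) contains a hyperbolic pair \((x,z)\) orthogonal to \(e\), \(y\) and \(\gamma\delta\). Since \(T_{\gamma\delta}\) fixes \(z\), we have \(z\in\gamma M\cap e^\perp\subset N(e)\). Since \(M'\) is full, \(x\wedge y\in\n\). Thus \(y\in N(e)\) by \eqref{eq:rule}.

The space \(L\cap e^\perp\) is spanned by the vectors \(y=y_1-h(y_1,e)e'\) with \(y_1\) in some \(\gamma M\). Choose a hyperbolic pair \((x,z)\) in \(M\) orthogonal to \(e\), \(e'\) and \(y_1\). By \eqref{eq:step} for \(x\), both \(y_1\) and \(h(y_1,e)e'\) lie in \(N(x)\). Hence \(x\wedge y\in\n\). As \(z\in N(e)\), rule \eqref{eq:rule} gives \(y\in N(e)\).
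\end{proof}

By Lemma~\ref{lem:local}, this applies with \(R_0=\Q\) to a local lattice \(L\) and any of its blocks.

Suppose now that \(v\in V\) satisfies
\begin{equation}\label{eq:rankone}
h(L,v)\subset\Q g\quad\text{for some }g\in G.
\end{equation}
Orthogonality to \(v\) is then at most one rational linear condition on \(L\). A \emph{test pair} is a hyperbolic pair that lies in a block of \(L\) and is orthogonal to \(v\). Every block of \(L\) contains one. We say that \(v\) is \emph{attached to \(L\)} if \(v\in N(e)\) for some test pair \((e,e')\). If \(L\) has a block, then every element of \(L\) is attached to \(L\), by Lemma~\ref{lem:chain}.

\begin{lemma}\label{lem:attached}
If \(v\) is attached to \(L\), then \(v\in N(e)\) for every test pair \((e,e')\).
\end{lemma}

\begin{proof}
Let \((e_1,e_1')\) be a test pair in a block \(W_1\) with \(v\in N(e_1)\). Its orthogonal complement in \(W_1\) has Witt index at least three. It therefore contains a hyperbolic pair \((x,z)\) orthogonal to \(e\) and \(v\). We have \(e_1'\in N(x)\) and \(e_1\wedge v\in\n\), so \eqref{eq:rule} gives \(v\in N(x)\). By Lemma~\ref{lem:chain} we have \(z\in N(e)\). Applying \eqref{eq:rule} to \(x\wedge v\) gives \(v\in N(e)\).
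\end{proof}

\subsection{Local lattices along a compact family}

Fix \(y\in X^\circ\) and a lift \(\wt y\).

\begin{lemma}\label{lem:cover}
Let \(K\subset\PP(E_2(y))\) be a compact set of sections with an isolated singular point at \(y\). There are finitely many local lattices \(L_i\) at \(\wt y\), given by data \((B_i,O_i)\) centred at members of \(K\), and open sets \(O_i'\subset O_i\) covering \(K\), with the following property. Near each point of \(O_i'\cap O_j'\), there is a local lattice of a member of \(K\) whose vanishing cycles are vanishing cycles of both \(L_i\) and \(L_j\).
\end{lemma}

\begin{proof}
By compactness, choose finitely many \((B_i,O_i)\) and open sets \(O_i''\) covering \(K\), with \(\overline{O_i''}\subset O_i\). For each \(s\in K\), choose data \((B_s,O_s)\) with \(B_s\subset\bigcap_iB_i\). We require that \(O_s\subset O_i\) if \(s\in\overline{O_i''}\), and that \(O_s\cap O_i''=\emptyset\) otherwise. Put \(O_i'=O_i''\cap\bigcup_sO_s\). A point of \(O_i'\cap O_j'\) lies in some \(O_s\), and then \(O_s\subset O_i\cap O_j\).
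\end{proof}

\begin{proposition}\label{prop:transitive}
Suppose that \(\PP(E_2(y))\) contains a line all of whose members have an isolated singular point at \(y\). Then the vanishing cycles form one \(\Gamma_0\)-orbit up to sign.
\end{proposition}

\begin{proof}
The \(\Gamma_0\)-orbits of vanishing cycles, taken up to sign, form a local system of sets on \(U\), on which \(\pi_1(U)\) acts transitively. Apply Lemma~\ref{lem:cover} to the line. By Lemma~\ref{lem:local}(2), each \(L_i\) defines a section of this local system, and these sections agree on the overlaps. We obtain a section over \(U\cap\bigcup_iO_i'\).

The set \(\bigcup_iO_i'\) contains a general line. By Zariski's theorem, the loops in the intersection of that line with \(U\) generate \(\pi_1(U)\). Hence one orbit is fixed by \(\pi_1(U)\), and it is the only orbit.
\end{proof}

The next proposition is what makes our bound independent of \(G\).

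\begin{proposition}\label{prop:holonomy}
Suppose that \(\PP(E_2(y))\) contains an irreducible projective surface \(P\) all of whose members have an isolated singular point at \(y\) adjacent to \(\kappa\). Then \(RW\) is full over \(R\) for some block \(W\).
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cover} to \(P\). Each \(L_i\) has a block. Near each point of \(O_i'\cap O_j'\), the local lattices \(L_i\) and \(L_j\) have a common block.

For \(\sigma\in\mathrm{GL}(E)\), put
\[
C_\sigma=\{c\in\wt\Lambda\mid p(c)\in D\cap\sigma P\}.
\]
For general \(\sigma\) this is an irreducible curve. To see this, consider the irreducible variety of pairs \((c,[a:b])\), where \(a,b\in E\setminus\{0\}\), \([a]=p(c)\in D\) and \([b]\in P\). Its image in \(\PP(E\oplus E)\) has dimension \(N+2\). The set \(C_\sigma\) is the preimage of the general linear subspace \(\{a=\sigma b\}\), which has codimension \(N+1\). So Bertini's theorem \cite[Theorem~1.1]{FL} applies.

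The variety of triples \((c,s,\sigma)\in\wt\Lambda\times P\times\mathrm{GL}(E)\) with \(p(c)=\sigma s\) is also irreducible. Choose a general point of it close to \(((\wt y,s_0),s_0,1)\), for some \(s_0\in P\). Then \(C_\sigma\) is connected and \(\sigma P\subset\bigcup_iO_i'\). Moreover, \(C_\sigma\) contains a point \(c_0=(\wt x_0,f_0)\) with \(f_0\in O_{i_0}'\) and \(\wt x_0\in\wt B_{i_0}\) for some \(i_0\).

Let \(c=(\wt x,f)\in C_\sigma\) with \(f\in O_i'\). The node \(\pi(\wt x)\) is not on \(\partial B_i\). If it is outside \(B_i\), then \(\delta(c)\) is orthogonal to \(L_i\). Otherwise \(\wt x\in g\wt B_i\) and \(\delta(c)\in gL_i\) for some \(g\). In both cases \eqref{eq:rankone} holds, so we may ask whether \(\delta(c)\) is attached to \(L_i\).

The answer is invariant under parallel transport near \(f\), so it is locally constant in \(c\). It is independent of \(i\), because by Lemma~\ref{lem:attached} it can be tested in a common block. It is therefore constant on \(C_\sigma\). At \(c_0\) the answer is positive, since \(v=\delta(c_0)\) lies in \(L_{i_0}\). As \(C_\sigma\) is stable under \(G\), we conclude that \(gv\) is attached to \(L_{i_0}\) for every \(g\in G\).

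By Lemma~\ref{lem:local}(2), some block \(W\) of \(L_{i_0}\) contains \(v\). Choose a hyperbolic pair \((u,u')\) in \(W\cap v^\perp\), and let \(W_1\) be its orthogonal complement in \(W\). By Lemma~\ref{lem:attached}, the subspace
\[
W_2=\{w\in W\cap u^\perp\mid Rw\subset N(u)\}
\]
contains the nonzero vector \(v\in W_1\). It is stable under \(x\wedge w\) for all isotropic \(x\in W_1\) and all \(w\in W\cap u^\perp\cap x^\perp\), because these elements of \(\n\) are \(R\)-linear and kill \(u\). Those with \(w\in W_1\) span the orthogonal or symplectic Lie algebra of \(W_1\). Hence \(W_1\subset W_2\). Taking \(w=u\) then gives \(u\in W_2\).

Since \(RW\cong R\otimes_\Q W\), this proves \(RW\cap u^\perp\subset N(u)\). The same holds for \(u'\), and Proposition~\ref{prop:criterion} shows that \(RW\) is full.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
Let \(X\subset\PP^N\) be an irreducible variety of dimension \(r\ge2\) that is not covered by curves of span at most \(23\). Let \(\wt X\to X^\circ\) be any connected finite \'etale Galois cover of a smooth dense open subset, with group \(G\). Then \(V\) contains a free \(\Q[G]\)-module of rank \(24\), and \(\Gamma\) has finite index in \(\Aut_G(V_\Z)\).
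\end{theorem}

\begin{proof}
We may replace \(\PP^N\) by the linear span of \(X\). By Proposition~\ref{prop:surface} below, Propositions~\ref{prop:transitive} and~\ref{prop:holonomy} apply at a general point \(y\). Thus \(M=RW\) is full for some block \(W\), and \(V=\sum_{\gamma\in\Gamma_0}\gamma M\).

Let \((u,u')\) be a hyperbolic pair in \(M\). Lemma~\ref{lem:chain}, now with \(R_0=R\), gives \(N(u)=u^\perp\) and \(N(u')=u'^\perp\). The theorem follows from Proposition~\ref{prop:criterion} applied to \(V\).
\end{proof}

\section{Existence of degenerate hyperplane sections}

\subsection{Contact loci}

Let \(\Lambda_\infty\subset\Lambda\) be the closed set of pairs \((x,f)\) such that \(x\) is a non-isolated singular point of the section defined by \(f\). It is the union of the positive-dimensional components of the fibres of \(p\). The next lemma adapts the classical proof that general contact loci are linear.

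\begin{lemma}\label{lem:contact}
If a component \(S\) of \(\Lambda_\infty\) dominates \(X\) and has codimension \(c\) in \(\Lambda\), then \(X\) is covered by curves of span at most \(c+1\).
\end{lemma}

\begin{proof}
Let \((x,f)\) be a general point of \(S\). The fibre of \(p|_S\) has a component \(Z\ni x\) of dimension \(k\ge1\). The cone over \(p(S)\) has dimension \(N-c-k\); let \(\Theta\subset E\) be its tangent space at \(f\).

Let \(x'\in Z\) be close to \(x\). Since \(S\to p(S)\) is a submersion at \((x',f)\), each \(\dot f\in\Theta\) comes from an arc \((x_t,f_t)\) in \(S\) through \((x',f)\). Differentiate \(f_t(x_t)=0\) at \(t=0\). Because \(f\) is singular at \(x'\), we get \(\dot f(x')=0\).

Thus \(Z\) lies in the linear space defined by \(\Theta\), which has dimension \(c+k\). Cutting \(Z\) by \(k-1\) general hyperplanes through \(x\) gives the required curve.
\end{proof}

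\subsection{A complete surface of singular sections}

\begin{proposition}\label{prop:surface}
Suppose that \(X\) is not covered by curves of span at most \(23\), and let \(y\) be general. Then \(\PP(E_2(y))\) contains a line as in Proposition~\ref{prop:transitive} and a surface as in Proposition~\ref{prop:holonomy}.
\end{proposition}

\begin{proof}
Linear sections of \(X\) give curves of span at most \(N-r+1\). Hence \(\dim E_2(y)=N-r\ge23\). Let \(Q_\infty\subset E_2(y)\) be the cone consisting of \(0\) and the forms with a non-isolated singular point at \(y\). By Lemma~\ref{lem:contact}, it has codimension at least \(23\). So a general line avoids \(\PP(Q_\infty)\).

Let \(\m\) be the maximal ideal of germs at \(y\). Let \(\Sigma\subset\m^2/\m^{14}\) be the closure of the set of jets that, in some coordinates, have the form
\[
\kappa+t_1z_1z_2^9+t_2z_1z_2^{10}+t_3z_1z_2^{11}.
\]
It is irreducible, and weighted rescaling shows that it is a cone. If \(J\) is the Jacobian ideal of \(\kappa\), then \(\m^{14}\subset\m J\). The orbit of \(\kappa\) under coordinate changes therefore has codimension
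\[
\dim\m^2/\m J=(24+r)-(1+r)=23.
\]
The three added monomials are independent modulo \(J\), so \(\Sigma\) has codimension at most \(20\). These monomials and all monomials in \(\m^{14}\) have weight greater than one. Hence every isolated singularity with jet in \(\Sigma\) is adjacent to \(\kappa\).

A local trivialization of \(\mathcal O(1)\) gives a linear map \(E_2(y)\to\m^2/\m^{14}\). The preimage of \(\Sigma\) contains \(0\). Let \(Q\) be one of its irreducible components. It is a cone of codimension at most \(20\), so \(\dim Q\ge3\) and \(Q\cap Q_\infty\) has codimension at least three in \(Q\). A general two-dimensional linear section \(P\) of \(\PP(Q)\) is irreducible and avoids \(\PP(Q_\infty)\).
\end{proof}

\subsection{Varieties not covered by lines}

In this subsection \(G=1\). We allow \(X\) to be covered by curves of small span, and we put \(c_r=\binom{13r-12}{r}\).

\begin{theorem}\label{thm:divisors}
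Suppose that \(X\) is covered neither by lines nor by divisors of span less than \(c_r\). Then \(V\neq0\) and \(\Gamma\) is arithmetic. More precisely, \(V\) is an orthogonal sum of subspaces permuted by \(\Gamma\), and \(\Gamma\) has finite index in the stabilizer of this decomposition in \(\Aut(V_\Z)\).
\end{theorem}

\begin{proof}
We first construct a block. Let \(x\) be very general, and let \(\mathcal B_k(x)\subset X^\circ\) be the base locus of \(E_k(x)\). For the \(r\) values \(k=1,13,\ldots,1+12(r-1)\), the codimension of \(E_k(x)\) is at most \(c_r\). So \(\mathcal B_k(x)\) has span less than \(c_r\), and hence has dimension at most \(r-2\) at \(x\). These dimensions are nondecreasing, so two consecutive ones agree. Thus \(\mathcal B_k(x)\) and \(\mathcal B_{k+12}(x)\) have, for some \(k\), a common component \(Y\ni x\) of codimension at least two.

Following \cite{EKL}, we show that every \(\varphi\in E_{k+12}(x)\) has multiplicity at least \(13\) along \(Y\). Extend \(\varphi\) to a local algebraic family \(\varphi_{x'}\in E_{k+12}(x')\), and put \(\Phi(x',y')=\varphi_{x'}(y')\). Its derivatives of order at most \(12\) in \(x'\) lie in \(E_k(x')\). They therefore vanish on a component \(\mathcal Y\) of \(\{(x',y')\mid y'\in\mathcal B_k(x')\}\) containing \(\{x\}\times Y\). As \(x\) is general, \(\mathcal Y\) contains the diagonal, and so dominates the second factor. At a general point of \(\mathcal Y\), its tangent space and the \(x'\)-directions then span all directions. Hence \(\Phi\) has multiplicity at least \(13\) along \(\mathcal Y\), which proves the claim.

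Take \(\varphi\) general, and let \(y\) be a general point of \(Y\). We divide all forms by a fixed \(\ell\in E\) with \(\ell(y)\ne0\). By Bertini's theorem, the critical locus of \(\varphi\) near \(y\) is \(Y\). An isolated singularity of multiplicity at least \(13\) in at least two variables is stably adjacent to \(\kappa\), since all its monomials have weight at least one. So if \(Y\) is a point, Lemma~\ref{lem:local} gives a block.

Suppose that \(\dim Y>0\). The closure \(\overline Y\) contains no line through \(x\), so its dual variety is a hypersurface, by biduality. Hence some \(\psi\in E\) vanishes at \(y\) and restricts to a function on \(Y\) with a nondegenerate critical point there. Choose coordinates \((z,w)\) at \(y\) with \(Y=\{z=0\}\). Thom's condition holds near the general point \(y\) \cite{Hi}. Together with the \L ojasiewicz gradient inequality, it gives
\begin{equation}\label{eq:thom}
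|\partial_w\varphi|+|\varphi|=o(|\partial_z\varphi|)\qquad(z\to0),
\end{equation}
uniformly for small \(w\). In particular, \(\varphi(z,0)\) has an isolated critical point.

Let \(\rho\) be a small Milnor radius for \(\varphi(z,0)\), let \(\tau\ll\rho\) be one for \(\psi(0,w)\), and let \(0<\eta\ll\theta\ll\tau\). On \(B=\{|z|\le\rho,\ |w|\le\tau\}\), consider
\[
F_s(z,w)=\varphi(z,sw)+\eta\,\psi(sz,w),\qquad 0\le s\le1.
\]
We claim that the fibres over the disc \(|t|\le\eta\theta\) are transversal to the boundary strata of \(B\), and that all critical values lie in the interior of this disc.

Along \(|z|=\rho\), transversality holds because \(F_s(\cdot,w)\) is close to \(\varphi(\cdot,0)\). Elsewhere, only points with \(\partial_zF_s=0\) need attention. At such points \(\partial_z\varphi(z,sw)=O(\eta)\), so \(z\to0\) as \(\eta\to0\). Then \eqref{eq:thom} gives
\[
F_s/\eta=\psi(0,w)+o(1),\qquad \partial_wF_s/\eta=\partial_w\psi(0,w)+o(1).
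\]
Transversality along \(|w|=\tau\) follows from that for \(\psi(0,w)\). At a critical point we get \(w\to0\) and \(F_s=o(\eta)\). This proves the claim.

Consequently, Morsifications of \(F_0\) and \(F_1\) on \(B\) have distinguished systems of vanishing cycles with the same intersection matrices. The function \(F_0\) has a single critical point, which is adjacent to \(\kappa\). The function \(F_1=\varphi+\eta\psi\) is Morsified by a general nearby pencil of hyperplanes, as in Lemma~\ref{lem:local}. Hence \(X^\vee\) is a hypersurface and \(V\) contains a block \(W\).

Put \(V_1=\sum_{\gamma\in\Gamma_0}\gamma W\). By the Picard--Lefschetz formula, a \(\Gamma_0\)-stable subspace either contains a given vanishing cycle or is orthogonal to it. Since the intersection diagram of a block is connected, the same holds for blocks. So each \(\Gamma\)-translate of \(V_1\) is equal or orthogonal to \(V_1\). The translates span \(V\), and therefore form an orthogonal decomposition into nondegenerate subspaces. Lemma~\ref{lem:chain} and Proposition~\ref{prop:criterion} apply to each of them.
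\end{proof}

\section{Specialization to Fermat Deformations}

Let \(T=(\C^\times)^n/\C^\times\), and let \(X_A\subset\PP^{m-1}\) be the closure of its image under the monomials of \eqref{eq:family}. Then \(r=n-1\). We take \(X^\circ=T/G_A\) and \(\wt X=T\), so that \(Z_f\) is the part in \(T\) of a member \(Y_f\) of \eqref{eq:family}.

\begin{lemma}\label{lem:valuation}
Suppose that an irreducible subvariety \(Z\subset X_A\) of dimension \(k\) and span \(b\) meets \(X^\circ\). Then some affine map of rank \(k\) on the affine span of \(A\) takes at most \(b+1\) values on \(A\).
\end{lemma}

\begin{proof}
Fix \(a_0\in A\). Among the functions \(X^{a-a_0}|_Z\) with \(a\in A\), choose \(k\) algebraically independent ones. Take a real valuation of \(\C(Z)\), trivial on \(\C\), whose values on them are linearly independent over \(\Q\). Then \(a\mapsto\operatorname{val}(X^{a-a_0})\) is an affine map of rank at least \(k\) to a \(\Q\)-vector space. Functions with distinct valuations are linearly independent, so it takes at most \(b+1\) values on \(A\). Compose it with a suitable projection to \(\Q^k\).
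\end{proof}

\begin{theorem}\label{thm:fermat}
Let \(Y_f\) be a smooth member of the family \eqref{eq:family}.
\begin{enumerate}[(1)]
\item If \(w(A)\ge25\), the monodromy group has finite index in the group of \(G_A\)-equivariant isometries of \(H^{n-2}(Y_f,\Z)^{\mathrm{prim}}\).
\item If \(F_A\) is not a sum of two polynomials in disjoint sets of variables, and \(A\) is not contained in \(c_{n-1}\) parallel lines, then the monodromy group on the \(G_A\)-invariant part of \(H^{n-2}(Y_f,\Z)^{\mathrm{prim}}\) is arithmetic.
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing the base by a dense Zariski open subset does not change the monodromy group, so we work over \(U\).

(1) By Lemma~\ref{lem:valuation} with \(k=1\), the variety \(X_A\) is not covered by curves of span at most \(23\). So Theorem~\ref{thm:main} applies, and it remains to identify \(V\).

The inclusion \(Z_f\subset Y_f\) preserves intersection numbers. The vanishing cycles span a \(G_A\)-stable local subsystem \(V'\) of the primitive cohomology, and \(V\) is the quotient of \(V'\) by its radical. Since \(V\) contains a nonzero free \(\Q[G_A]\)-module, every character occurs in \(V'\otimes\C\). Each nonzero eigenspace of the primitive cohomology is an irreducible connection \cite[\S3.3]{Ne}. It has regular singularities, so its local system is irreducible too. Hence \(V'\) is the whole primitive cohomology, and \(V=V'\).

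(2) The first hypothesis says that \(w(A)\ge3\). By Lemma~\ref{lem:valuation} with \(k=1\) and \(k=r-1\), Theorem~\ref{thm:divisors} applies to \(X_A\). The transfer for \(Z_f\to Z_f/G_A\) maps the span of its vanishing cycles onto a nonzero local subsystem of the invariant part, and multiplies intersection numbers by \(|G_A|\). We conclude by irreducibility, as in (1).
\end{proof}

\begin{example}
Fix \(n\) and \(m\), and choose \(a_{n+1},\ldots,a_m\) outside a suitable proper algebraic subset. Then any \(n-1\) differences of points of \(A\) that form a forest are linearly independent. A nonconstant affine function therefore takes at least \(m-n+2\) values on \(A\), and Theorem~\ref{thm:fermat}(1) applies as soon as \(m-n\ge23\). In particular, for fixed \(n\) and \(m\ge n+23\), the proportion of Fermat deformations with arithmetic monodromy tends to one as \(d\to\infty\). On the other hand, the thin quintic family of the introduction has \(w(A)=3\), so the hypothesis on \(w(A)\) cannot be dropped.
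\end{example}

\begin{remark}
The Fermat monomials were used only to identify \(V\) with primitive cohomology. For Laurent polynomials with any full-dimensional support \(A\subset\Z^r\), where \(r\ge2\) and \(w(A)\ge25\), the same proof gives arithmeticity on the vanishing lattice.
\end{remark}

\end{document}
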